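# Free field and interlacement percolation on transient transitive graphs: non-triviality and subcritical sharpness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h_*$ be the critical level for level-set percolation of the Gaussian free field, and let $u_*$ be the critical intensity for the vacant set of random interlacements. We prove that $0<h_*<\infty$ and $0<u_*<\infty$ on every bounded-degree graph whose heat kernel is uniformly $O(n^{-d/2})$ for some $d>2$. This includes all transient quasi-transitive graphs. On every transient quasi-transitive graph we also prove subcritical sharpness for the free field: cluster volumes have stretched exponential tails for all $h>h_*$. The main tools are differential inequalities for the probability that a cluster is hit by an independent interlacement.

## 1. Introduction

### Setting

Let $G$ be an infinite connected graph with vertex set $V$, degrees at most $D$, and edge conductances $c_{xy}\in[1/D,D]$. Put $\lambda_x=\sum_{y\sim x}c_{xy}$. Let $(X_n)$ be the associated random walk, with law $P_x$, and set
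$$p_n(x,y)=P_x(X_n=y)/\lambda_y,\qquad g(x,y)=\sum_{n\ge0}p_n(x,y).$$
Our hypothesis is that, for some real $d>2$,
$$\sup_{x,y}p_n(x,y)\le C_d\,n^{-d/2}\qquad(n\ge1).\tag{HK$_d$}$$

We call $G$ *quasi-transitive* if its conductance-preserving automorphisms have finitely many orbits. For such graphs we use two classical facts, which follow from the work of Gromov, Trofimov, Varopoulos, and Coulhon and Saloff-Coste; see [Wo, §§4, 5, 14].

- If balls of radius $r$ have at least $cr^d$ vertices, then (HK$_d$) holds.
- If $G$ is transient, then this volume bound holds with $d=3$.

The Gaussian free field $\varphi$ is the centred Gaussian field with covariance $g$. A vertex $x$ is *open at level $h$* if $\varphi_x>h$. Write $\mathcal C_x=\mathcal C_x(h)$ for the open cluster of $x$, which is empty if $x$ is closed. Set
$$\theta(h)=\sup_x\mathbb P(|\mathcal C_x(h)|=\infty),\qquad h_*=\inf\{h:\theta(h)=0\}.$$

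The interlacement set $\mathcal I^u$, always taken independent of $\varphi$, is characterised by
$$\mathbb P(\mathcal I^u\cap A=\emptyset)=e^{-u\operatorname{cap}A}\qquad(A\text{ finite}).$$
Its complement $\mathcal V^u$ is the vacant set. The critical intensity $u_*$ is the infimum of those $u$ for which $\mathcal V^u$ a.s. has no infinite component.

### Previous results

**Non-triviality.** The bound $h_*\ge0$ holds on all transient graphs [BLM, AS]. On $\mathbb Z^d$, $d\ge3$, one has $h_*<\infty$ [BLM, RS], $h_*>0$ [DPR1], and $0<u_*<\infty$ [S10, SS].

The most general result I know is due to Drewitz, Prévost and Rodriguez [DPR2]. They prove all these inequalities, and also local uniqueness at small positive levels. They assume two-sided polynomial bounds on volumes and on $g$, together with a sectional isoperimetric condition. Among Cayley graphs this covers the transient ones of polynomial growth.

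Other results concern special classes:

- Various trees are treated in [Te, S16, AS].
- Teixeira [Te] proved $u_*<\infty$ on nonamenable graphs, and $u_*>0$ on $G\times\mathbb Z$ when $G$ satisfies a six-dimensional isoperimetric inequality.
- Chiarini, Liu and Nitzschner [CLN] recently proved $h_*<\infty$ and $0<u_*<\infty$ on supercritical Bernoulli clusters. These do not satisfy (HK$_d$).

**Sharpness.** Sharpness for the free field on $\mathbb Z^d$ is due to Duminil-Copin, Goswami, Rodriguez and Severo [DGRS]. Muirhead [Mu] proved subcritical sharpness for a wide class of Gaussian fields on $\mathbb Z^d$ and $\mathbb R^d$. Regular trees are treated in [AČ]. Panagiotis and Severo [PS, §1] record both the finiteness of $h_*$ and sharpness on more general transient graphs as open problems.

### New results

**Theorem 1.** *Assume* (HK$_d$) *for some $d>2$. There are constants $0<c_0\le C_0<\infty$, depending only on $D,d,C_d$, such that*
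$$c_0\le h_*\le\sqrt{2u_*}\le C_0 .$$
*In particular, $0<h_*<\infty$ and $0<u_*<\infty$ on every transient quasi-transitive graph.*

The two outer inequalities are new. The middle one follows from known couplings.

**Theorem 2.** *Let $G$ be transient and quasi-transitive, and let $o\in V$.*

*(a) For every $h>h_*$ there is $c>0$ such that, for all $n\ge1$,*
$$\mathbb P(|\mathcal C_o(h)|\ge n)\le e^{-cn^{1/5}}.$$

*(b) Suppose that balls of radius $r$ have volume at least a constant times $r^d$, for some $d\ge5$. Then for every $h>h_*$ there is $c>0$ such that, for all $n\ge1$,*
$$\mathbb P(|\mathcal C_o(h)|\ge n)\le e^{-cn^{1-2/d}},\qquad \mathbb P\big(\mathcal C_o(h)\text{ reaches distance }n\text{ from }o\big)\le e^{-cn}.$$

*(c) There is $c>0$ such that $\theta(h)\ge\min\{1/6,\ c(h_*-h)^5\}$ for all $h<h_*$.*

No amenability or unimodularity is assumed. On graphs of superpolynomial growth, (b) applies with every $d\ge5$. The volume exponent in (b) is the one obtained for $\mathbb Z^d$ in [PS]. The exponents in (a) and (c) are not claimed to be optimal. We do not prove supercritical sharpness, that is, tail bounds for finite clusters when $h<h_*$.

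### Method

Our starting point is Sznitman's observation [S18], building on [Lu, S16], that level and interlacement intensity can be exchanged. On the cable graph, for $a\ge0$, deleting the clusters above level $a$ that meet an independent $\mathcal I^{a\rho+\rho^2/2}$ produces the level set above $a+\rho$. He notes that this leads to a differential inequality in the two parameters.

Discrete clusters satisfy no such exact identity. We prove instead two differential inequalities, (7) and (13), for the probability that a discrete cluster, or its closure, meets $\mathcal I^u$. The first gives $h_*>0$, and Sznitman's theorem then gives $u_*>0$. The second gives sharpness. Other borrowed ideas are credited where they are used.

In Sections 2–4, the constants $c,C$ depend only on $D,d,C_d$.

## 2. Potential theory

For a finite set $K$, let $H_K=\inf\{n\ge0:X_n\in K\}$. For every $x\in V$, let
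$$\operatorname{es}_K(x)=\lambda_xP_x(X_n\notin K\text{ for all }n\ge1).$$
The equilibrium measure is $e_K=\operatorname{es}_K1_K$, and $\operatorname{cap}K$ is its total mass. Capacity is increasing in $K$, and
$$\sum_yg(x,y)e_K(y)=1\quad(x\in K),\qquad \operatorname{cap}K\ge\frac{|K|^2}{\sum_{x,y\in K}g(x,y)}.\tag{1}$$

Put $q=d/(d-2)$ and $g_0=\sup_{x,y}g(x,y)<\infty$. By (HK$_d$), for $0<s\le g_0$ there is an integer $1\le t(s)\le Cs^{1-q}$ such that $\sum_{n>t(s)}p_n(x,y)\le s/2$ for all $x,y$. Hence
$$g(x,y)>s\quad\Longrightarrow\quad\sum_{n\le t(s)}p_n(x,y)\ge s/2.\tag{2}$$
Summing over $y$ gives, for all $s>0$,
$$|\{y:g(x,y)>s\}|\le Cs^{-q}.\tag{3}$$
So the $i$-th largest value of $g(x,\cdot)$ is at most $Ci^{-1/q}$, and (1) yields
$$\operatorname{cap}K\ge c|K|^{1/q}.\tag{4}$$
Accordingly, we give infinite sets infinite capacity.

Define the neighbourhood
$$N_s(K)=K\cup\{x:g(x,y)>s\text{ for some }y\in K\}.$$

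**Lemma 3.** *For finite $K$ and $0<s\le g_0$,*
$$\sum_{x\in N_s(K)}\operatorname{es}_K(x)\le Cs^{-q}\operatorname{cap}K.$$

*Proof.* For $x\notin K$, $y\in K$ and $n\ge1$, reversibility gives
$$\lambda_xP_x(H_K=n,\ X_n=y)=\lambda_yP_y(X_1,\dots,X_n\notin K,\ X_n=x).$$
Multiply by $\operatorname{es}_K(x)/\lambda_x$ and sum over $x$ and $y$. By the Markov property,
$$\sum_{x\notin K}\operatorname{es}_K(x)P_x(H_K=n)=\operatorname{cap}K .$$
If $x\in N_s(K)\setminus K$, then (2) and the strong Markov property give $P_x(H_K\le t(s))\ge s/(2g_0)$. Summing the last display over $1\le n\le t(s)$ therefore gives
$$\sum_{x\in N_s(K)\setminus K}\operatorname{es}_K(x)\le 2g_0s^{-1}t(s)\operatorname{cap}K.$$
The vertices of $K$ contribute a further $\operatorname{cap}K$. ∎

## 3. Positivity of $h_*$

Fix $o\in V$ and $h\ge0$. Let $K$ consist of $o$, the cluster $\mathcal C_o(h)$, and all neighbours of this cluster. Equivalently, $y\in K$ if and only if some path from $o$ to $y$ has all its vertices open, except possibly the last. The set $K$ is increasing in $\varphi$.

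For $u>0$ put
$$W=e^{-u\operatorname{cap}K},\qquad m(u)=\mathbb P(K\cap\mathcal I^u\ne\emptyset)=1-\mathbb EW.$$
Any expression multiplied by $W$ is read as zero when $K$ is infinite. Then
$$m'(u)=\mathbb E[W\operatorname{cap}K]\in(0,\infty),\qquad m(0+)=\mathbb P(|\mathcal C_o(h)|=\infty).$$

An open vertex of $K$ has all its neighbours in $K$, so $e_K$ is supported on closed vertices. We show that, on average, the field at these vertices lies a definite amount below $h$. A related boundary effect is used in two dimensions in [DWW].

**Proposition 4.** *There is $c_0=c_0(D,d,C_d)>0$ such that, for all $h\ge0$ and $u>0$,*
$$\mathbb E\Big[W\sum_xe_K(x)(h-\varphi_x)\Big]\ge c_0\,m'(u).\tag{5}$$

*Proof.* Define a probability measure $Q$ on pairs $(x,\varphi)$ by
$$Q[F]=\frac1{m'(u)}\sum_x\mathbb E[We_K(x)F(x,\varphi)].$$
We must show that $Q[h-\varphi_x]\ge c_0$.

*Step 1: decomposition around $x$.* For $k\ge0$ let $s_k=g_02^{-k}$ and $U_k=N_{s_k}(\{x\})$. These sets are finite and increasing, and $U_0=\{x\}$. Let $\tau_k$ be the exit time of the walk from $U_k$, and put
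$$Y_k=E_x[\varphi(X_{\tau_k})]=\mathbb E\big[\varphi_x\,\big|\,\varphi|_{U_k^c}\big],\qquad \xi_k=Y_{k-1}-Y_k\quad(k\ge1).$$
We have
$$\operatorname{Var}Y_k=\operatorname{Cov}(Y_k,\varphi_x)=E_x[g(x,X_{\tau_k})]\le s_k.$$
Thus $Y_k\to0$ a.s., and $Y_0=\sum_{k\ge1}\xi_k$.

By the Markov property of the field, on $U_k$ the field $\varphi$ is the harmonic extension of $\varphi|_{U_k^c}$ plus an independent centred Gaussian field $\zeta$. The covariances of $\zeta$ are nonnegative. Extending $\zeta$ by zero, we have $\xi_k=E_x[\zeta(X_{\tau_{k-1}})]$. Hence $\xi_k$ is an increasing function of $\zeta$ alone, and $\operatorname{Var}\xi_k\le\operatorname{Var}Y_{k-1}\le s_{k-1}$.

*Step 2: $Y_0$ is unlikely to be large under $Q$.* Let
$$B=\{K\cap U_k\ne\emptyset\}=\{x\in N_{s_k}(K)\}.$$
Stopping a path from $o$ at its first visit to $U_k$ shows that $B$ depends only on $\varphi|_{U_k^c}$. Also $e_K(x)\le1_B\operatorname{es}_K(x)$.

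The variable $W\operatorname{es}_K(x)$ is bounded and decreasing in $\varphi$. Gaussian vectors with nonnegative covariances are positively associated [Pit]. Applying this to $\zeta$, conditionally on $\varphi|_{U_k^c}$, gives for $t>0$
$$\mathbb E[We_K(x)1_{\xi_k>t}]\le\mathbb P(\xi_k>t)\,\mathbb E[1_BW\operatorname{es}_K(x)]\le e^{-t^2/(2s_{k-1})}\,\mathbb E[1_BW\operatorname{es}_K(x)].$$
Sum over $x$ and apply Lemma 3 inside the expectation. This gives
$$Q(\xi_k>t)\le C2^{kq}e^{-t^2/(2s_{k-1})}.$$
Since $\sum_k1/(2k^2)<1$, it follows that
$$Q(Y_0>L)\le\sum_{k\ge1}Q\Big(\xi_k>\frac L{2k^2}\Big)\le C\sum_{k\ge1}2^{kq}e^{-cL^22^k/k^4}\le\frac12\tag{6}$$
for a sufficiently large $L=L(D,d,C_d)$.

*Step 3: the value at $x$.* The weight $We_K(x)$ equals $1_{\varphi_x\le h}$ times a function of $\varphi|_{V\setminus\{x\}}$. So under $Q$, given $x$ and $\varphi|_{V\setminus\{x\}}$, the variable $\varphi_x$ has law $\mathcal N(Y_0,1/\lambda_x)$ conditioned to be at most $h$. The conditional mean of $h-\varphi_x$ is therefore
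$$\lambda_x^{-1/2}\,\omega\big(\lambda_x^{1/2}(Y_0-h)\big),\qquad\text{where }\ \omega(t)=\mathbb E[\mathsf N-t\mid \mathsf N\ge t]$$
and $\mathsf N$ is standard normal.

The function $\omega$ is positive and continuous, and tends to infinity at $-\infty$. As $h\ge0$ and $\lambda_x\le D^2$, the conditional mean is bounded below by a positive constant on $\{Y_0\le L\}$. Together with (6), this proves (5). ∎

We now use Sznitman's exchange rate $u=a^2/2$ between intensity and level. The Cameron–Martin shift below also appears in [PS, §2].

**Proposition 5.** *For $0\le h<c_0$ and $u>0$,*
$$(c_0-h)\sqrt{2u}\;m'(u)\le m(u).\tag{7}$$
*Consequently $h_*\ge c_0$.*

*Proof.* Put $a=\sqrt{2u}$. For a finite set $J$, write $M_J=\sum_xe_J(x)\varphi_x$. By (1), $M_J$ has variance $\operatorname{cap}J$, and covariance $1$ with $\varphi_y$ for each $y\in J$. Tilting by $\exp(-aM_J-u\operatorname{cap}J)$ thus shifts the field on $J$ by $-a$.

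Let $A$ be a possible finite value of $\mathcal C_o$, including $\emptyset$, and let $J$ be the corresponding value of $K$. The event $\{\mathcal C_o(h)=A\}$ depends only on $\varphi|_J$, so
$$\mathbb E\big[We^{-aM_K};\ \mathcal C_o(h)=A\big]=\mathbb P(\mathcal C_o(h+a)=A).$$
Summing over $A$ gives $\mathbb E[We^{-aM_K}]\le1$. On the other hand,
$$e^{-aM_K}\ge1-aM_K=1+a\sum_xe_K(x)(h-\varphi_x)-ah\operatorname{cap}K.$$
By (5) we get $1\ge1-m(u)+a(c_0-h)m'(u)$, which is (7).

The function $u^{-1/2}$ is integrable at zero. Integrating the bound that (7) gives on $(\log m)'$ over $(0,1]$, we obtain
$$\mathbb P(|\mathcal C_o(h)|=\infty)=m(0+)\ge m(1)\,e^{-\sqrt2/(c_0-h)}>0.\qquad∎$$

## 4. Finiteness of $u_*$, and proof of Theorem 1

We adapt Ráth's dyadic argument for $\mathbb Z^d$ [Ra]. His nested boxes are replaced by last exits from the neighbourhoods $N_s$, so that no upper bound on volume growth is needed.

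**Proposition 6.** *We have $u_*\le C$.*

*Proof.* To every infinite self-avoiding path $\gamma=(\gamma_0,\gamma_1,\dots)$ we associate sets $A_k(\gamma)\subset\gamma$ that contain $\gamma_0$ and have $2^k$ elements. Let $A_0(\gamma)=\{\gamma_0\}$.

Suppose $A_k$ has been defined for all paths. Let $\gamma'$ be the part of $\gamma$ strictly after its last visit to the finite set $N_{4^{-k}}(A_k(\gamma))$, and put
$$A_{k+1}(\gamma)=A_k(\gamma)\cup A_k(\gamma').$$
The two parts are disjoint, and $g\le4^{-k}$ between them.

Let $\mathcal E_k=\sup_\gamma\sum_{x,y\in A_k(\gamma)}g(x,y)$. Then $\mathcal E_{k+1}\le2\mathcal E_k+2$, so $\mathcal E_k\le(g_0+2)2^k$. By (1),
$$\operatorname{cap}A_k(\gamma)\ge2^k/(g_0+2).$$

Let $n_k$ be the supremum over $x$ of the number of possible sets $A_k(\gamma)$ with $\gamma_0=x$. The first vertex of $\gamma'$ is adjacent to $N_{4^{-k}}(A_k(\gamma))$, which by (3) has at most $C2^k4^{qk}$ elements. Hence $n_0=1$ and
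$$n_{k+1}\le C2^{(1+2q)k}n_k^2.$$
It follows that $2^{-k}\log n_k\le C\sum_{j\ge0}(j+1)2^{-j}\le C$.

If $x$ lies in an infinite component of $\mathcal V^u$, then for each $k$ one of these sets is vacant. This has probability at most
$$\exp\big(2^k(C-u/(g_0+2))\big),$$
which tends to zero as $k\to\infty$ when $u>C(g_0+2)$. ∎

*Proof of Theorem 1.* We use two published results about the free field $\tilde\varphi$ on the cable graph, in which each edge is replaced by an interval.

- On any transient weighted graph, the components of $\{\tilde\varphi>0\}$ a.s. have finite capacity [DPR3, Theorem 1.1].
- If these components are a.s. bounded and $\sup_xg(x,x)<\infty$, then for each $\rho>0$ the set $\{\varphi>\rho\}$ is stochastically dominated by $\mathcal V^{\rho^2/2}$ [S18, Theorem 1.1 with $a=0$].

An unbounded component contains infinitely many vertices, so it has infinite capacity by (4). Thus the first result supplies the hypothesis of the second, and $h_*\le\sqrt{2u_*}$. Propositions 5 and 6 give the other two inequalities. ∎

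## 5. A decision-tree inequality for Gaussian vectors

We need a version of the OSSS inequality [OSSS] in which the Gaussian directions to be revealed are chosen adaptively. The proof combines the hybrid argument of [OSSS] with the rotation argument of Maurey and Pisier [Pis].

Let $Z$ be a standard Gaussian vector in a finite-dimensional Euclidean space. Let $\phi_z=\langle v_z,Z\rangle$ for $z$ in a finite set $\Lambda$, where the $v_z$ are linearly independent.

An *exploration* is a sequence of random orthogonal projections $0=\Pi_0\le\Pi_1\le\dots\le\Pi_N$, each taking finitely many values, such that $\Pi_j$ is a measurable function of $(\Pi_1,\dots,\Pi_{j-1},\Pi_{j-1}Z)$. By induction, for deterministic projections $0=\pi_0\le\pi_1\le\dots\le\pi_j$,
$$\text{the event }\{\Pi_1=\pi_1,\dots,\Pi_j=\pi_j\}\text{ depends only on }\pi_{j-1}Z.\tag{8}$$

Let $\Gamma$ be a $[0,1]$-valued measurable function of $(\Pi_1,\dots,\Pi_N,\Pi_NZ)$. Both the exploration and $\Gamma$ may also depend on a finite-valued random variable independent of $Z$. In that case (8) holds for each value of this variable. Define
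$$R=\max_{z\in\Lambda}\ \mathbb E\sum_{j=1}^N\|(\Pi_j-\Pi_{j-1})v_z\|.$$
Here $\|(\Pi_j-\Pi_{j-1})v_z\|^2$ is the drop in the conditional variance of $\phi_z$ at step $j$.

**Lemma 7.** *For every bounded, measurable, increasing $F:\mathbb R^\Lambda\to\mathbb R$,*
$$\operatorname{Cov}(F(\phi),\Gamma)\le2R\,\frac d{dt}\Big|_{t=0}\mathbb EF(\phi+t\mathbf 1).$$

*Proof.* Since $\phi$ is nondegenerate, the derivative equals $\mathbb E[F(\phi)\ell(\phi)]$ for a fixed linear function $\ell$. By mollification and dominated convergence, we may therefore assume that $F$ is smooth with bounded gradient. Write $F(\phi)=f(Z)$, and condition on the auxiliary variable.

Let $Z'$ be an independent copy of $Z$, and put $Z^j=\Pi_jZ'+(I-\Pi_j)Z$. Then $Z^0=Z$. By (8), $Z^N$ is standard Gaussian conditionally on $(\Pi_1,\dots,\Pi_N,\Pi_NZ)$. Hence
$$\operatorname{Cov}(f(Z),\Gamma)=\mathbb E[\Gamma(f(Z^0)-f(Z^N))]\le\sum_j\mathbb E|f(Z^{j-1})-f(Z^j)|.$$

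Fix $j$ and condition on $\{\Pi_1=\pi_1,\dots,\Pi_j=\pi_j\}$. By (8), this does not change the law of $(Z',(I-\pi_{j-1})Z)$. With $\sigma=\pi_j-\pi_{j-1}$, set
$$Z(\alpha)=\pi_{j-1}Z'+(I-\pi_j)Z+\cos\alpha\ \sigma Z+\sin\alpha\ \sigma Z',\qquad0\le\alpha\le\pi/2.$$
This path joins $Z^{j-1}$ to $Z^j$. For each $\alpha$, the vector $Z(\alpha)$ is standard Gaussian. Its derivative in $\alpha$ is independent of it and has the law of $\sigma Z'$. Since $\partial_zF\ge0$, the conditional expectation of $|f(Z^{j-1})-f(Z^j)|$ is at most
$$\frac\pi2\sqrt{\frac2\pi}\ \sum_z\|\sigma v_z\|\ \mathbb E[\partial_zF(\phi)],$$
where the last expectation is unconditional.

Now average over the projections and the auxiliary variable, and sum over $j$. This proves the lemma, because $\sum_z\mathbb E[\partial_zF(\phi)]$ is the derivative in the statement. ∎

## 6. Proof of Theorem 2

From now on $G$ is transient and quasi-transitive, so (HK$_3$) holds. Constants may depend on $G$.

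Decision trees were brought to sharpness proofs in [DRT], and were applied to strongly correlated Euclidean fields in [Mu]. Exploring from an independent random set in a covariance inequality follows Hutchcroft [Hu].

### 6.1 The exploration

For $\kappa\in[0,1]$ let
$$g^\kappa(x,y)=\sum_{n\ge0}(1+\kappa)^{-n-1}p_n(x,y).$$
This is the Green function of the network with killing measure $\kappa\lambda$.

The transition operator $P$ is a self-adjoint contraction on $\ell^2(\lambda)$, so $(1+\kappa-P)^{-1}$ decreases in $\kappa>0$ as a quadratic form. Passing to the limit at zero shows that $g-g^\kappa$ is positive semidefinite. We may thus write $\varphi=\psi+\varphi^\kappa$, where $\psi$ and $\varphi^\kappa$ are independent centred Gaussian fields and $\varphi^\kappa$ has covariance $g^\kappa$. We have
$$\operatorname{Var}\psi_z\le\sum_n\min\{1,\kappa(n+1)\}\,p_n(z,z)\le C\kappa^{1/2},\qquad\sum_xg^\kappa(z,x)\le C/\kappa.\tag{9}$$

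Fix a level $h$, a vertex $o$, a finite set $\Lambda\ni o$, and a random set $\mathcal G\subset V$ independent of the fields. Let $\mathcal C^\Lambda$ be the open cluster of $o$ in the subgraph induced on $\Lambda$. Explore as follows.

1. Reveal all of $\psi|_\Lambda$ in one step.
2. Reveal $\varphi^\kappa$ successively on sets $S_1,S_2,\dots$. Here $S_1=\mathcal G\cap\Lambda$, and $S_{j+1}$ consists of the vertices of $\Lambda\setminus(S_1\cup\dots\cup S_j)$ adjacent to an open vertex of $S_j$.

Realise $(\psi|_\Lambda,\varphi^\kappa|_\Lambda)$ as a linear image of a standard Gaussian vector, and project onto the span of the functionals revealed so far. This gives an exploration in the sense of Section 5. It finds all open clusters in $\Lambda$ that meet $\mathcal G$, so it determines
$$\Gamma=1\{\mathcal C^\Lambda\cap\mathcal G\ne\emptyset\}.$$
By Lemma 7, every increasing function $F$ of $\mathcal C^\Lambda$ satisfies
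$$\operatorname{Cov}(F,\Gamma)\le2R\,(-\partial_h\mathbb EF),\qquad R\le C\kappa^{1/4}+\max_{z\in\Lambda}\sum_{j\ge1}\mathbb E\sqrt{\Delta_j(z)}.\tag{10}$$
Here $\Delta_j(z)$ is the drop in the conditional variance of $\varphi^\kappa_z$ when $S_j$ is revealed. We claim that
$$\Delta_j(z)\le C\sum_{x\in S_j}g^\kappa(z,x)^2,\qquad\Delta_j(z)\le\max_{x\in S_j}g^\kappa(z,x).\tag{11}$$

Indeed, given its values on a set $T$, the field $\varphi^\kappa$ has covariance $g^\kappa_T$, the Green function of the walk that is also killed on $T$. Revealing one more vertex $x\notin T$ lowers the variance at $z$ by $g^\kappa_T(z,x)^2/g^\kappa_T(x,x)$. Since $0\le g_T^\kappa\le g^\kappa$ and $g^\kappa_T(x,x)\ge1/(2\lambda_x)$, the first bound follows.

For the second bound, let $T=S_1\cup\dots\cup S_{j-1}$. By the strong Markov property, $\Delta_j(z)=\sum_{x\in S_j}\nu(x)g_T^\kappa(x,z)$. Here $\nu$ is the hitting distribution of $T\cup S_j$ for the killed walk from $z$, and it has mass at most one.

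**Lemma 8.** *Let $b>0$. Suppose that $\mathbb P(x\in\mathcal G)\le b$ and $\mathbb P(\mathcal C_x(h)\cap\mathcal G\ne\emptyset)\le b$ for all $x$. Then $\kappa$ can be chosen so that*
$$R\le Cb^{1/5}.\tag{12}$$

*Proof.* We may assume $b\le1$. A vertex of $\bigcup_jS_j$ either lies in $\mathcal G$ or has a neighbour whose cluster meets $\mathcal G$. So each vertex lies in this disjoint union with probability at most $(D+1)b$. By (11) and (9),
$$\sum_j\mathbb E\sqrt{\Delta_j(z)}\le C\sum_xg^\kappa(z,x)\,\mathbb P\Big(x\in\bigcup_jS_j\Big)\le Cb/\kappa.$$
Take $\kappa=b^{4/5}$ in (10). ∎

### 6.2 Trading intensity for level

Define
$$\mu(h,u)=\max_x\mathbb P(\mathcal C_x(h)\cap\mathcal I^u\ne\emptyset),\qquad\mu^\Lambda(h,u)=\mathbb P(\mathcal C^\Lambda(h)\cap\mathcal I^u\ne\emptyset).$$
Both functions are non-increasing in $h$ and non-decreasing in $u$. Since there are finitely many orbits, $\mu(h,0+)=\theta(h)$.

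Take $\mathcal G=\mathcal I^u$ and $F=\mathbb E[\Gamma\mid\varphi]=1-e^{-u\operatorname{cap}\mathcal C^\Lambda}$. Then $\operatorname{Cov}(F,\Gamma)=\operatorname{Var}F$, and
$$F^2=2F-\big(1-e^{-2u\operatorname{cap}\mathcal C^\Lambda}\big).$$
Also $\mathbb P(x\in\mathcal I^u)\le Cu$. So (10) and (12) give
$$2\mu^\Lambda(h,u)-\mu^\Lambda(h,2u)-\mu^\Lambda(h,u)^2\le C\big(u+\mu(h,u)\big)^{1/5}\big(-\partial_h\mu^\Lambda(h,u)\big).\tag{13}$$
The constant does not depend on $h,u,o$ or $\Lambda$.

**Lemma 9.** *There is $C_2$ with the following property. If $\theta(h)<b\le1/6$, then*
$$\mu(h+C_2b^{1/5},u)=O(\sqrt u)\qquad\text{as }u\downarrow0.$$

*Proof.* We first show that there is $C_1$ such that, for every level $h$ and all $0<u\le b\le1/6$,
$$\mu(h,u)\le b\quad\Longrightarrow\quad\mu(h+C_1b^{1/5},u/2)\le2b/3.\tag{14}$$

Put $f(t)=\mu^\Lambda(t,u/2)$ for $t\ge h$, so that $f\le b$. As long as $f(t)>2b/3$, the left side of (13) at $(t,u/2)$ is at least
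$$4b/3-b-b^2\ge b/6.$$
For such $t$ we get $-f'(t)\ge cb^{4/5}$. Therefore $f(h+C_1b^{1/5})\le2b/3$ for a suitable $C_1$. Letting $\Lambda\uparrow V$ and maximising over $o$ proves (14).

Now suppose $\theta(h)<b\le1/6$. Choose $0<u_0\le b$ with $\mu(h,u_0)\le b$. Iterate (14) with $u_k=2^{-k}u_0$ and $b_k=(2/3)^kb$, noting that $u_k\le b_k$. The total increase in level is $\sum_kC_1b_k^{1/5}=C_2b^{1/5}$. Hence, for all $k$,
$$\mu(h+C_2b^{1/5},2^{-k}u_0)\le(2/3)^k\le2^{-k/2}.$$
Monotonicity in $u$ completes the proof. ∎

*Proof of Theorem 2(c).* The conclusion of Lemma 9 implies $\theta(h+C_2b^{1/5})=0$. If $\theta(h)<1/6$, letting $b\downarrow\theta(h)$ gives $h_*\le h+C_2\theta(h)^{1/5}$. ∎

### 6.3 Tail bounds

Fix $h>h_*$ and choose levels $h_*<h_1<h_2<h$. Constants may now depend on these levels. It suffices to prove the bounds for large $n$, since $\mathbb P(\mathcal C_o\ne\emptyset)<1$.

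We use (10) repeatedly in the following way. Let $A$ be an increasing event of $\mathcal C^\Lambda$. Suppose that, at all levels in an interval $[t_1,t_2]$,
$$\mathbb E[\Gamma\mid\varphi]\ge\tfrac12\ \text{ on }A,\qquad\mathbb E\Gamma\le\tfrac14,\qquad R\le R_0.$$
Then $\operatorname{Cov}(1_A,\Gamma)\ge\mathbb P(A)/4$, and integrating (10) gives
$$\mathbb P(A\text{ occurs at level }t_2)\le\exp\Big(-\frac{t_2-t_1}{8R_0}\Big).\tag{15}$$
Our bounds will be uniform in $\Lambda$, so they pass to the limit $\Lambda\uparrow V$.

*Proof of Theorem 2(a).* Apply Lemma 9 at a level in $(h_*,h_1)$, with $b$ small. This gives $\mu(h_1,u)\le C\sqrt u$.

Take $\mathcal G=\mathcal I^{1/n}$ and $A=\{\operatorname{cap}\mathcal C^\Lambda\ge n\}$. On $A$ we have $\mathbb E[\Gamma\mid\varphi]\ge1-e^{-1}$. On $[h_1,h_2]$ we have $\mathbb E\Gamma\le Cn^{-1/2}$, and $R\le Cn^{-1/10}$ by Lemma 8. So (15) gives
$$\mathbb P(\operatorname{cap}\mathcal C_o(h_2)\ge n)\le e^{-cn^{1/10}}.$$
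The vertex $o$ was arbitrary, so by (4),
$$\max_x\mathbb E|\mathcal C_x(h_2)|^k<\infty\qquad\text{for every }k.\tag{16}$$

Next let $\mathcal G$ contain each vertex independently with probability $1/n$, and take $A=\{|\mathcal C^\Lambda|\ge n\}$. Again $\mathbb E[\Gamma\mid\varphi]\ge1-e^{-1}$ on $A$. By (16), on $[h_2,h]$ we have $\mathbb E\Gamma\le C/n$, and Lemma 8 applies with $b=C/n$. Now (15) gives (a). ∎

*Proof of Theorem 2(b).* Here (HK$_d$) holds with $d\ge5$, so $q=d/(d-2)\in(1,5/3]$. We take $\kappa=0$, so that $\psi=0$, and work at levels in $[h_2,h]$.

Suppose that $\mathbb P(x\in S_j)\le\delta$ for all $x$. Split the first sum in (11) according to whether $g(z,x)>s$. By Jensen's inequality and dyadic summation of (3),
$$\mathbb E\sqrt{\Delta_j(z)}\le C\delta\sum_{x:\,g(z,x)>s}g(z,x)+C\Big(\delta\sum_{x:\,g(z,x)\le s}g(z,x)^2\Big)^{1/2}\le C\delta s^{1-q}+C(\delta s^{2-q})^{1/2}.$$
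Taking $s=\delta^{1/q}$ gives
$$\mathbb E\sqrt{\Delta_j(z)}\le C\delta^{1/q}.\tag{17}$$

If $x\in S_j$ with $j\ge2$, there is an open path with one vertex in each of $S_1,\dots,S_{j-1}$ that ends at a neighbour of $x$. Hence
$$\mathbb P(x\in S_j)\le\sum_{y\sim x}\mathbb P\big(|\mathcal C_y|\ge j-1,\ \mathcal C_y\cap\mathcal G\ne\emptyset\big).\tag{18}$$

*Volume.* Use the independent set $\mathcal G$ of density $1/n$ and the event $A=\{|\mathcal C^\Lambda|\ge n\}$ again. Each term in (18) is at most $n^{-1}\mathbb E[|\mathcal C_y|;\,|\mathcal C_y|\ge j-1]$. By (16), $\mathbb P(x\in S_j)\le Cn^{-1}j^{-4}$ for all $j\ge1$. Then (17) gives
$$R\le Cn^{-1/q}\sum_jj^{-4/q}\le Cn^{-(1-2/d)},$$
and (15) gives the volume bound.

*Radius.* Write $\operatorname{dist}$ for the graph distance. The Carne–Varopoulos bound [Wo, §14] states that $p_k(x,y)\le C\exp(-\operatorname{dist}(x,y)^2/(2k))$ for $k\ge1$. Use it for $k\le\operatorname{dist}(x,y)^{5/3}$, and use (HK$_5$) for larger $k$. This yields
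$$g(x,y)\le C(1+\operatorname{dist}(x,y))^{-5/2}.\tag{19}$$

Let $\Lambda$ be the ball of radius $n$ about $o$, and let $A$ be the event that $\mathcal C^\Lambda$ reaches distance $n$. Let $\mathcal G$ be the sphere of radius $k$ about $o$, with $k$ uniform in $\{1,\dots,n\}$. Then $\Gamma=1$ on $A$, and $\mathbb E\Gamma\le\mathbb E|\mathcal C_o|/n\le C/n$.

Fix $z$, condition on $k$, and put $r=|k-\operatorname{dist}(o,z)|$. We have two bounds.

- By (16) and (18), $\mathbb P(x\in S_j\mid k)\le Cj^{-40}$. So (17) gives $\mathbb E[\sqrt{\Delta_j(z)}\mid k]\le Cj^{-20}$ for all $j$.
- If $j\le r/2$, then $S_j$ is at distance at least $r/2$ from $z$. The second bound in (11), with (19), gives $\sqrt{\Delta_j(z)}\le C(1+r)^{-5/4}$.

For $j\le r/2$, take the geometric mean of these bounds with weights $1/10$ and $9/10$. For $j>r/2$, use the first bound alone. In both cases
$$\mathbb E\big[\sqrt{\Delta_j(z)}\,\big|\,k\big]\le Cj^{-2}(1+r)^{-9/8}.$$
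Each value of $r$ arises from at most two values of $k$. Summing over $j$ and averaging over $k$ therefore gives $R\le C/n$. Now (15) gives exponential decay. ∎
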